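\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\def\A{{\cal A}}\def\B{{\cal B}}\def\D{{\cal D}}\def\J{{\cal J}}
\def\Z{{\mathbb Z}}\def\N{{\sf N}}\def\e{\varepsilon}
\def\Ad{{\rm Ad}\,}\def\Tr{{\rm Tr}\,}\def\id{{\rm id}}\def\Inv{{\rm Inv}}
\title{\huge Solitons and the Chiral Central Charge of Invertible States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We apply the solitons of cyclic permutation orbifolds to invertible states of two-dimensional spin systems, where there is no conformal symmetry. We construct a homomorphism from the group of invertible bosonic phases to $8\Z$ which lifts the anomaly of the cyclic permutations, and we show that it is not zero. Thus invertible phases have a nontrivial integer valued invariant, as has been conjectured, and $\Z$ is a direct summand of their group.
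\end{abstract}

\section{Introduction}

Let $\psi$ be a pure state of a bosonic spin system on $\Z^2$ with finite dimensional sites, and assume that $\psi$ is invertible (cf. \S\ref{spin}). The phases of such states form an abelian group $\Inv$. Kitaev \cite{Ki} argued that a gapped phase has a chiral central charge, which lies in $8\Z$ when there are no anyons. This leads to the conjecture, recorded as open in \cite{S2}, that $\Inv$ carries a $\Z$-valued invariant. Our problem is to construct one.

Real valued candidates were proposed in \cite{KSp} and \cite{KSKA}. The first needs assumptions on thermal states, and the second is not an invariant of phases in general \cite{GL}. The closest earlier work is due to Sopenko. In \cite{S1} he used permutation twist defects to define an index which is expected to be the central charge modulo $24$. In \cite{S2} he refined it, by reflection positivity, to a sequence of $U(1)$-valued invariants, and conjectured that they determine the central charge. Jones, Sopenko and Thorngren \cite{JST} obtained a nontrivial invertible state with infinite dimensional sites from the $E_8$ conformal net. We prove:

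\begin{theorem}\label{main}
There is a homomorphism $c:\Inv\to8\Z$ such that:\par
(1) for every $m$, the anomaly of the cyclic permutation of $\psi^{\otimes m}$ (cf. Def. \ref{omega}) is $\exp(-2\pi i\,c(\psi)(m^2-1)/24)$;\par
(2) $c(\psi)\notin24\Z$ for some $\psi$. In particular $\Z$ is a direct summand of $\Inv$.
\end{theorem}

Our basic tool is the soliton of Longo and Xu \cite{LX} and of Kac, Longo and Xu \cite{KLX}. By the split property, a representation on the $m$-fold cover of the circle can be read, away from one point, as a representation of $m$ copies of a net. In \cite{KLX} the case $m=2$ gives a congruence modulo $4$ for the central charge. We carry out this construction for the cone algebras of $\psi$ (Prop. \ref{sol}).

The solitons lead to an anomaly of the trace. For suitable operators $x,y,z$ localized in three arcs which cover the circle,
\[
\Tr(xyz)=\kappa\,\Tr(yxz),\qquad \kappa^3=1
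\]
(Th. \ref{anomaly}, Th. \ref{cube}). On a long cover, exchanging two neighbouring factors of a product $t$ therefore multiplies $\Tr t^m$ by an $m$-th root of $\kappa$ in each of $m$ sectors. One sector is canonical, and these sectors form a character $\chi$ of the discrete group $\mathbb Q$ (Th. \ref{chi}). The integer comes from Th. \ref{cont}, which shows that $\chi$ is continuous, so that $\chi(s)=e^{2\pi ics/24}$. The numbers $\chi(1/m)$ are a thermal relative of the momentum polarization of \cite{TZQ}; cf. \cite{Za} for a recent physical proposal with twist operators.

We do not prove that $c$ equals the thermal Hall conductance, or that its image is all of $8\Z$. Nor do we compare $\chi$ with the invariants of \cite{S2}.

Background is collected in \S2, and the solitons are constructed in \S3. The anomaly is the subject of \S4, the character of \S5, and its continuity of \S6. We prove (1) of Th. \ref{main} in \S7 and (2) in \S8.

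\section{Elements of trace calculus and spin systems}

\subsection{Conventions}
Hilbert spaces are separable. For a set $S$ of sites in $\Z$ or $\Z/N$, $S^{+d}$ is its $d$-neighbourhood and $S^{-d}$ is the complement of $(S^c)^{+d}$.

By Lidskii's theorem $\Tr(ab)=\Tr(ba)$ when both products are of trace class. For $E$ of trace class, the numbers $\Tr E^n$ with $n$ large determine the nonzero eigenvalues with multiplicity, and $\limsup|\Tr E^n|^{1/n}$ is the spectral radius. Eigenvalues of maximal modulus are called {\em peripheral}.

{\sc Refs:} \cite{Si,T}.

\subsection{Networks}
A {\em network} is a finite directed graph without directed cycles, which may have open input and output edges. Each edge carries a Hilbert space. Each vertex carries a bounded operator from the tensor product of its incoming edges to that of its outgoing edges. The {\em value} of the network is the composite operator, and its {\em weight} is the product of the norms of the vertices.

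A {\em source} is a vertex without incoming edges, and a {\em sink} is one without outgoing edges. A trace class operator $T$ is the value of a network of weight $\|T\|_1$, made of one source and one sink joined by an auxiliary edge.

\begin{lemma}\label{net}
If no directed path joins an input to an output, then the trace norm of the value is at most the weight. The trace is the value of the closed network obtained by joining each output to the corresponding input.
\end{lemma}
\begin{proof}
The vertices which cannot be reached from an input compose to a vector in $H_{\rm out}\otimes H'$. The others compose to a functional on $H_{\rm in}\otimes H'$. So the value is a product of two Hilbert--Schmidt operators, and its trace is the functional applied to the vector.
\end{proof}

\subsection{Invertible states}\label{spin}
A spin system has a Hilbert space at each $x\in\Z^2$. The dimensions are bounded, except in \S8 where we also use infinite dimensional sites and locally normal states. We write $\mathfrak A(\Gamma)$ for the quasi-local algebra of a region $\Gamma$.

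An operator is {\em almost localized} at $x$ if its distance from the algebra of the ball of radius $r$ about $x$ is $O(r^{-\infty})$. A {\em locally generated automorphism} (LGA) is the time one evolution of a Hamiltonian $\sum_xh_x(t)$, with $h_x(t)$ bounded and almost localized at $x$, uniformly in $x$ and $t$. We use three consequences of the Lieb--Robinson bounds.
\begin{itemize}
\item LGAs form a group, and preserve almost localization uniformly.
\item If $\alpha,\beta$ are generated by $h_x,h'_x$, then $\alpha\beta^{-1}$ is generated by $\beta_t(h_x-h'_x)$.
\item If $\|h_x\|=O(|x|^{-\infty})$, then $\alpha=\Ad u$ with $u$ almost localized at $0$.
\end{itemize}
Two pure states are in the same {\em phase} if, after stacking with pure product states, they differ by an LGA. A state $\psi$ is {\em invertible} if $\psi\otimes\psi'=\psi_0\circ\alpha$ for some state $\psi'$, pure product state $\psi_0$ and LGA $\alpha$.

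{\sc Refs:} \cite{KS,NSY}.

\section{Rings and their solitons}

\subsection{Covers}
We fix $L=100$.
\begin{definition}
A {\bf ring} $\A$ is a family of commuting infinite factors $\A_i$, $i\in\Z/L$, which generate $B(H)$. Put $\A(S)=\bigvee_{i\in S}\A_i$. The ring is {\bf trivial} if there is a factorization $H=\bigotimes_iK_i$ with
\[
\A_i\subset B(K_{i-1}\otimes K_i\otimes K_{i+1}),\qquad B(K_i)\subset\A([i-1,i+1]).
\]
It is {\bf invertible} if $\A\otimes\B$ is trivial for some ring $\B$, called an inverse.
\end{definition}
From now on $\A$ is invertible, and we fix $\B$ and a factorization for $\A\otimes\B$. Put $K_S=\bigotimes_{i\in S}K_i$.

Let $N$ be a multiple of $L$. A {\em representation of length $N$} is a compatible family of normal representations of $\A(I)$, for the intervals $I\subset\Z/N$ of at most $20$ sites, in which the algebras of distinct sites commute.

The ring $\A\otimes\B$ has such a representation on $K_{\Z/N}$. Every other one is a multiple of it, because the $B(K_i)$ are commuting type I factors. By restriction $\A$ and $\B$ have representations $\pi,\pi'$ of length $N$. For any choice of these, $\pi\otimes\pi'$ is a type I factor representation. Hence $\A$ has a unique irreducible representation $H_N$ of length $N$, and $H^\A_N\otimes H^\B_N=K_{\Z/N}$. We use the notation $\A(S)$ on $H_N$ as well. For a given interval $I$, the algebra $\A(I)\subset B(K_{I^{+1}})$ does not depend on $N$.

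\begin{lemma}\label{basic}
(1) $\A(S^c)'\subset\A(S^{+2})$.\par
(2) The algebras of intervals at mutual distance at least $3$ generate their tensor product. There is a type I factor between $\A(I)$ and $\A(I^{+4})$.\par
(3) Let $J^{+4}\subset I$. If an automorphism $\theta$ of $\A(I)$ preserves $\A(J)$ and fixes $\A_i$ pointwise for $i\notin J$, then $\theta=\Ad v$ with $v\in\A(J^{+2})$.
\end{lemma}
\begin{proof}
Ad (1): If $a\in\A(S^c)'$, then $a\otimes1\in B(K_{S^{+1}})\subset(\A\otimes\B)(S^{+2})$.

Ad (2): These algebras act on disjoint sets of the $K_i$. Apply this to $I$ and the complement of $I^{+2}$. The commutant of their join is infinite, so the tensor product is spatial. Now use (1).

Ad (3): $\theta\otimes\id$ preserves $(\A\otimes\B)(J^{+2})$ and fixes $B(K_i)$ for $i\in J^{+3}\setminus J^{+1}$. These generate $B(K_{J^{+3}})$, where $\theta\otimes\id$ is therefore $\Ad v$ with $v\in B(K_{J^{+1}})$. Both automorphisms fix the remaining $\A_i\otimes\B_i$. Since $v$ commutes with $\B$, it lies in $\A(J^{+2})$.
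\end{proof}

\subsection{Constructions of solitons}
Let $\D=\A^{\otimes m}$, and let $g$ be the cyclic permutation of $H_N^{\otimes m}$. For $i\in\Z$, let the $a$-th copy of $\A$ act on the sites $[i+2,i+N-2]+aN$ of $H_{mN}$. By (2) of Lemma \ref{basic} this is a normal representation of $\D([i-1,i+1]^c)$. It has infinite commutant, as does the defining one, so it is implemented by a unitary $V_i:H_N^{\otimes m}\to H_{mN}$. This is the construction in \S6 of \cite{KLX}, with $H_{mN}$ in place of the vacuum representation. Put $w_{ij}=V_i^*V_j$ for $i+10\le j\le i+N-10$.

\begin{proposition}\label{sol}
$w_{ij}\in\D([i-3,j+3])$ and $w_{ij}w_{jk}=w_{ik}$. The automorphism $\Ad w_{ij}$ equals $\Ad g$ on $\D([i+2,j-2])$, is trivial outside $[i-1,j+1]$, and preserves $\D([i-3,i+3])$ and $\D([j-3,j+3])$. Consequently, if $i<a<b<j$ are at least $10$ apart,
\begin{equation}\label{three}
w_{ij}=w_-w_+w_{ab},\qquad w_-\in\D([i,a]^{+3}),\quad w_+\in\D([b,j]^{+3}).
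\end{equation}
\end{proposition}
\begin{proof}
The action away from $i$ and $j$ is read off from the labelling of the sheets, and (1) of Lemma \ref{basic} gives the localization. Let $x\in\D([i-1,i+1])$. Both $V_ixV_i^*$ and $V_jxV_j^*$ commute with the algebras of all sites which do not lie over $[i-1,i+1]$. So they belong to the algebra of the sites over $[i-3,i+3]$, which $V_j^*$ carries onto $\D([i-3,i+3])$. Also $w_{ij}xw_{ij}^*$ commutes with $\D([i-1,i+1]^c)$. Hence $\Ad w_{ij}^{\pm1}(x)\in\D([i-3,i+3])$, and likewise at $j$. For (\ref{three}) take $w_-=w_{ia}$ and $w_+=w_{ab}w_{bj}w_{ab}^*$.
\end{proof}

\begin{definition}\label{omega}
Let $I\supset[i-10,i+10]$. A {\bf soliton} at $i$ is an automorphism $\rho$ of $\D(I)$ which preserves $\D([i-3,i+3])$, is trivial to the left of this interval, and equals $\Ad g$ to its right. By Lemma \ref{basic}, $\rho$ is unique up to inner automorphisms, and $\rho^m=\Ad v$. The {\bf anomaly} $\omega_m$ is the Connes obstruction, given by $\rho(v)=\omega_mv$.
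\end{definition}
This is the usual anomaly of an orbifold (cf. \cite{Bi,EG}, and \cite{Og} for spin systems). The proof of the next proposition is modelled on the gluing of standard forms in \cite{BDH}.

\begin{proposition}\label{flip}
$\omega_2=1$.
\end{proposition}
\begin{proof}
Let $M=\A(I)$. On the standard space of $M\otimes M$, let $J$ be the modular conjugation and $u$ the canonical implementation of $\rho$. Then $uJ=Ju$ and $u^2=vJvJ$. The antiunitary $\J=vu^*J$ satisfies
\[
\J\rho(a)\J^{-1}=JaJ,\qquad \J^2=v\,J\rho^{-1}(v)J\,u^{-2}=\omega_2 .
\]
Put $P=\rho(M\otimes1)\vee J(1\otimes M)J$. The algebras $P$ and $\J P\J^{-1}$ commute and generate all bounded operators, so we have an irreducible $P$-bimodule. It is enough to show that it is the standard one, for then $\J$ is a multiple of a modular conjugation of $P$, and $\J^2=1$.

If a tensor product of two such bimodules is standard, so is each factor. We may therefore assume that the ring is trivial. Then $M=M_-\otimes M_+$, where the factors $M_\pm$ act on the $K_j$ on the two sides of $i$. An inner change of $\rho$ does not change the class of the bimodule, so we may take for $\rho$ the flip of $M_+\otimes M_+$. Now
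\[
P=M_-\otimes M_-'\otimes1\otimes B(L^2(M_+)),
\]
and $\J$ is $J$ followed by the flip of the last two factors. This is a standard form.
\end{proof}

\section{The anomaly of the trace}

\subsection{Gates}
A {\em shape} is a pair of intervals $I^\circ\subset I$, called the {\em core} and the {\em support}. The two components of $I\setminus I^\circ$ are the {\em margins}. To {\em worsen} a shape by $d$ is to pass to $(I^\circ)^{-d}\subset I^{+d}$.

A {\em cycle} consists of $q\ge3$ shapes placed in order around $\Z/N$ and covering it. We require that only consecutive supports meet, that no three meet, and that each margin lies in the core of the neighbour on its side. The cycle has {\em clearance} $d$ if it remains a cycle after worsening by $d$.

\begin{definition}
An operator on $K_I$ is {\bf tight} if it is a finite sum of values of networks in which every directed path from an input to an output begins and ends in the same margin. A {\bf gate} of $\A$ is a finite sum of slices $(\id\otimes\varphi)(G)$, with $G$ tight and $\varphi$ a normal functional on $\B(I^{+1})$. Gates of $\B$ are defined symmetrically. A {\bf positive gate} is an operator $yy^*$, where $y$ is a gate.
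\end{definition}
The weight of a slice is $\|\varphi\|$ times that of $G$, and weights add in sums. Slicing an injective positive trace class operator on $K_I$ with a state gives an injective gate, so these exist for every shape.

\begin{lemma}\label{gates}
There is an absolute constant $r$ such that the following hold after worsening shapes by $r$.\par
(1) If $x,x'$ are gates of $\A,\B$ of the same shape, then $x\otimes x'$ is tight, and the weights multiply. This remains true if $x$ is a gate with respect to another inverse of $\A$.\par
(2) Take a product of gates for some consecutive shapes of a cycle, not going all the way round, with each shape occurring at least once. It is a gate whose support is the union of the supports and whose margins are the two outer margins.\par
(3) Such a product for the whole cycle is of trace class.
\end{lemma}
\begin{proof}
Ad (1): Let $x,x'$ be slices of $G,G'$ by $\varphi,\varphi'$, where $G$ belongs to $\A\otimes\tilde\B$. Regard this ring as an auxiliary system. Let $w=w_{ij}$ implement the flip of the two copies of $\A$ on $I^{+1}$. Then $x\otimes x'$ is the slice of $w(G'\otimes G)w^*$ by the functional $\varphi'\otimes\varphi$ of the auxiliary system. This functional is given by a source and a sink. Factor $w$ as in (\ref{three}), with $w_{ab}$ acting inside the core. A path from an input which enters $w_{ab}^*$ ends inside $G'$ or $G$, and $w_\pm$ only enlarge the margins.

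Ad (2), (3): First consider tight operators. A path which passes through one of them is in one of its margins. Only this shape and one neighbour act on these sites. The path therefore stays there, and it cannot pass through the neighbour. So only the two outer margins carry paths from inputs to outputs. For the whole cycle there are no such paths, and Lemma \ref{net} applies. For gates, tensor with injective gates of $\B$, use (1), and slice.
\end{proof}

No argument below loses more than a fixed multiple of $r$ in clearance. We fix a sufficiently large lower bound for the clearance of cycles and do not record these losses.

\subsection{Twisted traces}
Let $x_j$, $j\in\Z/q$, be gates forming a cycle, and let $t$ be their product in some order. If $x_j$ stands to the left of $x_{j+1}$ for exactly $p$ values of $j$, we call $k=p-q/2$ the {\em twist} of $t$ and put
\[
Z_m(k)=\Tr t^m .
\]
This depends only on $k$. Indeed a gate standing to the left of both neighbours can be moved cyclically to the right of both, and such moves connect all patterns with the same $p$.

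If $q$ is even, the product of the odd gates times the product of the even gates has twist $0$. So $Z_m(0)\geq0$ for positive gates, strictly if they are injective. By Lemma \ref{gates} we may {\em merge} consecutive gates into their product in any order; their internal twist is then added to that of the shorter cycle.

\begin{theorem}\label{anomaly}
There is a number $\kappa$ of modulus $1$ such that $Z_1(k+1)=\kappa Z_1(k)$ for all $N$ and all cycles of gates.
\end{theorem}
\begin{proof}
By merging $x_3,\dots,x_q$ we reduce to three gates $x,y,z$. Let $x',y',z'$ be gates of $\B$ of the same shapes. Each site is met by at most two of the three tight operators $x\otimes x'$, $y\otimes y'$, $z\otimes z'$. Their closed network therefore does not depend on the order, and
\[
\Tr(xyz)\Tr(x'y'z')=\Tr(yxz)\Tr(y'x'z').
\]
The left side is nonzero for some choice: take four injective positive gates and put $x=x_1$, $y=x_2$, $z=x_4x_3$, and similarly for $\B$. Keeping these $x',y',z'$, we get $\Tr(xyz)=\kappa\Tr(yxz)$ for all gates of the given shapes. Taking adjoints gives $|\kappa|=1$.

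Worsening does not change $\kappa$. Hence neither does moving an endpoint by one site. To change $N$ to $N'$, let $W$ be the complement of a short interval in the middle of the core of $z$. Choose unitaries $H_N\to H_{N'}$ for $\A$ and for $\B$ which intertwine the algebras of $W$. Their tensor product is the identity on $K_{W^{-1}}$. So it carries $z\otimes z'$ to a tight operator, and $z$ to a gate, and it fixes $x$ and $y$.
\end{proof}
Clearly $\kappa$ is multiplicative under tensor products of rings.

\begin{lemma}\label{block}
Given a cycle of $\nu q$ gates, let $X_l$ be the product of the $x_{l\nu+a-b}$, $0\le a,b<\nu$, in order of increasing $a+b$. The $X_l$ form a cycle of $q$ gates, positive if the $x_j$ are, and $Z^X_m(k)=Z^x_{m\nu}(\nu k)$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{gates}, and positivity from the symmetry of the word $X_l$. Take a product of the $X_l$ of twist $k$. For $l\nu\le j<(l+1)\nu$, order $x_j,x_{j+1}$ as $X_l,X_{l+1}$ are ordered. This defines $t$, of twist $\nu k$.

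In $X_l$ the letters $x_j,x_{j+1}$ alternate, beginning and ending with $x_j$. In $X_{l+1}$ they alternate, beginning and ending with $x_{j+1}$. In total each occurs $\nu$ times. Thus the product of the $X_l$ and the word $t^\nu$ have the same subword in every pair of noncommuting letters, and so they are equal.
\end{proof}

\begin{corollary}\label{period}
For a cycle of $q$ gates, $Z_m(k+m)=\kappa Z_m(k)$ if $|k|,|k+m|\le q/2-m$.
\end{corollary}
\begin{proof}
Merge $q-3m+1$ gates with internal twist $k+m/2$. Apply Lemma \ref{block} with $\nu=m$ to the resulting $3m$ gates, and then Th. \ref{anomaly}.
\end{proof}

\subsection{Comparing $\kappa$ with the anomaly of the solitons}
\begin{theorem}\label{cube}
$\omega_m=\kappa^{1-m^2}$. In particular $\kappa^3=1$ and $\kappa=\omega_3$.
\end{theorem}
\begin{proof}
Take a cycle $x_0,\dots,x_m,z$ of large clearance, with the $x_j$ injective and positive. Let $z$ be merged from many such gates, so that $x_0\cdots x_mz$ has twist $0$ before merging. Put $X_j=x_j^{\otimes m}$ and $Y=z^{\otimes m}$. By Cor. \ref{period},
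\begin{equation}\label{first}
0\ne\Tr(gX_0\cdots X_mY)=\kappa\Tr(gX_m\cdots X_0Y).
\end{equation}
Let $c_j$ lie $20$ sites to the right of the support of $x_j$, and $c_{-1}$ lie $20$ sites to the left of the support of $x_0$. Put $g_j=w_{c_{j-1}c_j}$, $f_j=g_0\cdots g_j$ and $Y'=f_m^*gY$. The unitary $f_m^*g$ is localized in the core of $z$, away from the $X_j$. By this and (\ref{three}), the $g_jX_j$ and $Y'$ form a cycle of gates of $\D$. The constant of $\D$ is $\kappa^m$, and $X_i$ commutes with $g_j$ for $j>i$. Hence
\begin{align}
\Tr(gX_0\cdots X_mY)&=\Tr\big((g_0X_0)\cdots(g_mX_m)Y'\big)\nonumber\\
&=\kappa^{m^2}\Tr\big((g_mX_m)\cdots(g_0X_0)Y'\big)\nonumber\\
&=\kappa^{m^2}\Tr(g_m\cdots g_0\,\tilde X_m\cdots\tilde X_0\,Y'),\label{second}
\end{align}
where $\tilde X_0=X_0$ and $\tilde X_j=g_{j-1}^*X_jg_{j-1}$.

Let $F=f_{m-1}\cdots f_0$. The $f_i$ with $i\ge j$ act on $X_j$ as $g$ does, so they fix it. Those with $i\le j-2$ commute with $X_j$ and $\tilde X_j$. Thus $\tilde X_j=F^*X_jF$. From $f_{m-1}^*f_mf_{m-1}=g_mf_{m-1}$ we get by induction $g_m\cdots g_0=F^*f_mF$.

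Near $c_{-1}$ every $\Ad f_j$ is the same soliton $\rho$. Let $\rho^m=\Ad v$ and $F=vU$. By Lemma \ref{basic}, $v$ is localized near $c_{-1}$ and $U$ near $[c_0,c_{m-1}]$. So $v$ commutes with $U$ and the $X_j$, and $U$ commutes with $Y'$. Since
\[
UF^*f_mFU^*=v^*f_mv=\omega_mf_m,
\]
the last trace in (\ref{second}) is $\omega_m\Tr(gX_m\cdots X_0Y)$. Comparison with (\ref{first}) gives the formula. The rest follows from Prop. \ref{flip}.
\end{proof}

\section{Identifying the dominant sector}

\subsection{Transfer operators}
Fix $m$. A {\em system} is a periodic arrangement of shapes, called {\em slots}, whose repetitions give cycles. The period is a multiple of $L$ and contains an even number of slots. Each slot holds a finite formal combination $\sum p_\alpha[x_\alpha]$ of gates. We define $Z(n;k)$, on a ring of $n$ periods, by extending $Z_m(k)$ multilinearly. It depends on a slot only through $\sum p_\alpha x_\alpha^{\otimes m}$. By Cor. \ref{period},
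\[
Z(n;k)=\sum_{u^m=\kappa}u^kZ_u(n).
\]
We call $u$ a {\em sector}. Whenever we need enough slots in a period, we pass to a multiple of the period.

A system is {\em positive} if the $x_\alpha$ are positive gates, $p_\alpha\ge0$, and $Z(n;0)>0$ for all $n$. Then $Z(n;-k)=\overline{Z(n;k)}$, so $Z_u(n)$ is real. An odd number of consecutive slots can be merged without changing $Z$ or losing positivity: if $O$ is the product of the first, third, \dots, last gates, and $yy^*$ is the product of the others, use $y^*Oy$.

A {\em pair} is a system for $\A$ together with a positive system for $\B$ with the same slots. We write $Z'(n)$ for the untwisted trace of the latter. The pair is positive if the first system is positive too.

\begin{lemma}\label{transfer}
(1) For a pair there is a trace class operator $E$, polynomial in the $p_\alpha$, with $Z(n;0)Z'(n)=\Tr E^n$ for $n\ge2$. Likewise there are $E_u$ with $Z_u(n)Z'(n)=\Tr E_u^n$.\par
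(2) Consider a ring made of $n$ periods of one pair and $\tilde n$ periods of another. In the slot at each junction allow, in each of the $m$ layers, any network whose paths from inputs to outputs begin and end in the union of the margins. Then the trace has the form $\Tr(E^{n-3}G\tilde E^{\tilde n-3}\tilde G)$. The operators $G,\tilde G$ converge in norm under bounded strong$^*$ convergence of the vertices at the junctions. The same holds for one pair and one junction.
\end{lemma}
\begin{proof}
By Lemmas \ref{gates} and \ref{net} the trace is the value of a closed network. As in the proof of Lemma \ref{gates}, every directed path stays within three consecutive slots.

For each period, collect into one block the vertices in its first half and all vertices with a directed path to them. These blocks have only outgoing edges. The remaining vertices form blocks with only incoming edges. The two kinds alternate around the ring, and edges join only neighbouring blocks. Each block is a vector or a functional, hence a Hilbert--Schmidt operator between the spaces of edges on its two sides. Finite sums are included by passing the summation indices along with the edges. Let $E$ be the product of two consecutive blocks. A junction affects only the nearby blocks, which gives (2).

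To obtain $E_u$, merge $2m-1$ slots of each period into one slot, and let it hold $\frac1m\sum_{k=0}^{m-1}u^{-k}[t_k]$. Here $t_k$ is the product of their gates with internal twist $k$.
\end{proof}

The nonzero spectrum of $E$ is the union of those of the $E_u$. For a positive pair let $\mu>0$ be the spectral radius of $E$. We call $u$ {\em dominant} if $E_u$ has spectral radius $\mu$. Merging slots and multiplying the period do not change this notion.

\subsection{Two lemmas on positive pairs}
\begin{lemma}\label{common}
Any two positive pairs have a common dominant sector.
\end{lemma}
\begin{proof}
We cut both chains open and join them into one ring.

In one slot of the first chain, compress the tight operators by a product of finite rank projections on the $K_i$. The trace becomes $\Tr(E^{n-3}G)$, and $G\to E^3$ as the projections increase. So we may assume that the peripheral eigenvalues make a nonzero contribution to this sequence. Expand the compressed operators, in each layer, into elementary tensors across a point between the supports of the two neighbours. Some term $O(n)$ still has a nonzero peripheral part. It is the trace of an open chain, with finite rank operators at the ends which depend on the layer. Choose $\tilde O(\tilde n)$ in the same way for the second pair.

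Place both open chains on one ring, filling the sites between them with rank one projections. The trace is $M(n,\tilde n)=O(n)\tilde O(\tilde n)$. It has the form given in (2) of Lemma \ref{transfer}, and its part which is peripheral for both $E$ and $\tilde E$ is nonzero. This property is stable under small changes of $G,\tilde G$.

At a junction each layer has a finite rank operator $T$ on some $K_J$. By Lemma \ref{basic} there are type I factors $F,F'$ in $\A,\B$ with
\[
B(K_J)\subset F\otimes F'=B(K_J)\otimes F_1\subset B(K_{J^{+6}}).
\]
Replace $T$ by $T\otimes Q$, with $Q$ a large finite rank projection of $F_1$. A rank one operator of $F\otimes F'$ is a network made of a source, a sink and two unitary vertices on the sites $J^{+6}\setminus J$. Approximate the source and the sink by finite sums of product vectors. Both approximations are covered by Lemma \ref{transfer}. So we may assume that the junction operators lie in $pFp\otimes p'F'p'$, with $p,p'$ projections of finite rank in $F,F'$.

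Expand these operators into elementary tensors, and apply H\"older's inequality to the $m$ layers. This gives
\[
|M(n,\tilde n)|\le C\,Z(n,\tilde n)Z'(n,\tilde n),
\]
where the right side has $p$ and $p'$ at the junctions in every layer. The product of $p\otimes p'$ with its two neighbours is tight, so the product of $p$ with its two neighbours is a gate. Hence $Z(n,\tilde n)$ splits into sectors, and the right side is
\[
C\sum_u\Tr(E_u^{n-3}G_u\tilde E_u^{\tilde n-3}\tilde G_u).
\]
If no $u$ is dominant for both pairs, then $M(n+a,n+b)/(\mu\tilde\mu)^n$ decays exponentially in $n$, for all fixed $a,b$. The same then holds for the doubly peripheral part of $M$. After division by $\mu^n\tilde\mu^{\tilde n}$, that part is a nonzero exponential polynomial in $(n,\tilde n)$ with bases of modulus one. This is a contradiction.
\end{proof}

\begin{lemma}\label{unique}
There is a positive pair with only one dominant sector. One can require any given number of consecutive slots to hold single gates and to have large clearance. For two rings, one can find such pairs with the same slots.
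\end{lemma}
\begin{proof}
Let $z_1,\dots,z_5$ be injective positive gates of consecutive shapes. Put
\[
X=z_1z_2z_1,\quad Y=z_3z_2z_4z_3,\quad W=z_5z_4z_5,\quad a=z_1z_2z_3z_4z_5 .
\]
Then $X,Y,W$ are consecutive positive gates and $XYW=a^2$. The gates $G_\tau=(a+\tau a^*)(a+\tau a^*)^*$ are positive, and $(a^2)^{\otimes m}$ is the coefficient of $\bar\tau^m\tau^0$ in $G_\tau^{\otimes m}$. So $(XYW)^{\otimes m}$ is a linear combination of finitely many $G_{\tau_\alpha}^{\otimes m}$.

Fix a long string of injective positive gates, with large clearance, which has $X,Y,W$ in its interior. Among the positive pairs whose period contains this string, choose one with the least number of peripheral eigenvalues. Let $n_u$ of them belong to $E_u$. Double the period, and merge one of the two triples $X,Y,W$ into a positive gate $G$. Now put $[G]+\sum s_\alpha[G_{\tau_\alpha}]$ in this slot. For small complex $s$, let $P_u(s)$ be the product of the $n_u$ eigenvalues of $E_u(s)$ near the peripheral circle. It is holomorphic in $s$.

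For small $s\ge0$ the new pair is positive and contains the string. By minimality all these eigenvalues have the same modulus. Moreover $P_u(s)$ is real. So for dominant $u,u'$ we have
\[
P_u(s)^{2n_{u'}}=P_{u'}(s)^{2n_u}
\]
for small $s\ge0$, and hence for all small complex $s$.

On a suitable complex line the slot is equivalent to $[G]+\zeta[XYW]$. Replacing $G$ by $XYW$ raises the twist by one. Thus the eigenvalues of $E_u$ are multiplied by $1+\zeta u$, and the identity forces $u=u'$.

For two rings, minimize the total number of peripheral eigenvalues of two pairs with the same slots, and perturb one pair at a time.
\end{proof}

\subsection{The character of an invertible ring}
\begin{theorem}\label{chi}
(1) There is a unique character $\chi_\A:\mathbb Q\to U(1)$ such that, for each $m$, the sector $\chi_\A(1/m)$ is dominant for every positive pair. It satisfies $\chi_\A(1)=\kappa$.\par
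(2) $\chi_\A$ depends only on $\A$. It is multiplicative under tensor products, and $\chi_\A=1$ if $\A$ is trivial.
\end{theorem}
\begin{proof}
Ad (1): By Lemmas \ref{common} and \ref{unique}, exactly one sector $u_m$ is dominant for all positive pairs. We must show that $u_{m\nu}^\nu=u_m$. Take a pair as in Lemma \ref{unique} for $m\nu$ layers. Keep $2\nu-1$ consecutive slots with single gates in each period, and merge the others into one. Apply Lemma \ref{block}, numbering so that the merged slots have indices divisible by $\nu$. Each of them enters only one $X_l$, so we obtain a positive pair for $m$ layers. Its sector $v$ has trace $\sum_{u^\nu=v}Z_u(n)$. Hence its only dominant sector is $u_{m\nu}^\nu$.

Ad (2): Write $\chi(\A|\B)$ to show the choice of inverse and factorization. The tensor product of two pairs with the same slots, each with one dominant sector, has only the product sector dominant. So
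\[
\chi(\A_1\otimes\A_2|\B_1\otimes\B_2)=\chi(\A_1|\B_1)\chi(\A_2|\B_2).
\]
Let $\A$ be trivial. Products of injective positive trace class operators on the sites of its own factorization are gates for any $\B$, by (1) of Lemma \ref{gates}. We can choose them to commute. Then $Z_m(k)$ does not depend on $k$, and $\chi(\A|\B)=1$.

Finally, for arbitrary $\A$ and two choices $\B_1,\B_2$, we have
\[
\chi(\A|\B_j)\chi(\B_1|\A)=\chi(\A\otimes\B_1|\B_j\otimes\A)=1,\qquad j=1,2.\qedhere
\]
\end{proof}

\section{Continuity of the character}

\begin{definition}\label{tame}
Let $S$ be the flip of the two copies of $\A$ in $(\A\otimes\B)^{\otimes2}$. We call $\A$ {\bf tame} if, for some inverse and factorization, there are self-adjoint operators $\N_i\ge0$ on $K_i$, with nonzero kernels, such that $\log\Tr e^{-s\N_i}=o(1/s)$ as $s\to0$ and, as forms,
\begin{equation}\label{tameeq}
S(\N_i\otimes1)S\le C\Big(1+\sum_{|j-i|\le2}(\N_j\otimes1+1\otimes\N_j)\Big).
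\end{equation}
\end{definition}

\begin{theorem}\label{cont}
If $\A$ is tame, there is a unique $c\in8\Z$ with $\chi_\A(s)=e^{2\pi ics/24}$ for all $s\in\mathbb Q$.
\end{theorem}

We will join the twisted and untwisted traces by a polynomial which, for large $m$, nearly attains its maximal modulus at an interior point. Below, constants $C,c_1>0$ depend only on the ring and on the intervals $J_j$ chosen next.

\subsection{A special pair}
Put $\N(V)=\sum_{i\in V}\N_i$, and let $\Phi$ be a product of unit vectors in the kernels. Let ${\sf e},{\sf e}'$ be the slices onto $\A,\B$ by the restrictions of the state $\Phi$ to $\B,\A$. Fix intervals $J_j$, four in each period, which form cycles of large clearance. Write $a^{[\Lambda]}=\Lambda a/(\Lambda+a)$; this function of $a$ is operator monotone. Define
\[
x_j={\sf e}(e^{-\N(J_j)/2m})^2=1-X_j,\qquad h_j^\Lambda={\sf e}(\N(J_j)^{[\Lambda]}),\qquad h_j=\sup_\Lambda h_j^\Lambda .
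\]
The primed objects are defined in the same way with ${\sf e}'$. The $x_j,x'_j$ form a positive pair. Let $\mu$ be its growth rate per period.

Inequality (\ref{tameeq}) is local, so it holds on all covers, and it also holds with the two copies exchanged. Slicing the second copy with $\Phi$ sends $S(1\otimes a)S$ to ${\sf e}(a)$ and $S(a\otimes1)S$ to ${\sf e}'(a)$. This gives
\begin{equation}\label{up}
h_j+h'_j\le C(1+\N(J_j^{+2})).
\end{equation}
If we first conjugate (\ref{tameeq}) by $S$ and apply $a\mapsto a^{[\Lambda]}$, we get
\begin{equation}\label{down}
\N_i^{[\Lambda]}\le C(1+h_j^\Lambda+h_j'^\Lambda),\qquad i\in J_j^{-2},\quad 1\le\Lambda\le\infty.
\end{equation}
We also have
\begin{equation}\label{xh}
-m\log x_j\le h_j,\qquad mX_j\ge(1+\Lambda/2m)^{-1}h_j^\Lambda\quad(\Lambda\le2m).
\end{equation}
The first inequality is operator concavity of the logarithm. For the second, put $a=2m(1-x_j^{1/2})$ and note that $a\ge h_j^\Lambda$ and $mX_j\ge a^{[2m]}$.

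Fix $0<\e\le1/4$ and a large integer $b$, and let $n$ be a multiple of $b$. We call the slots $j\in4b\Z$ {\em links}. The slots between two consecutive links form a {\em block}. Cut the ring in the middle of each overlap of a link with a block. This divides the sites into link regions and block regions.

For an interval $V$, let $H_V$ be the sum of $h_j+h'_j$ over all $j$ with $J_j^{+2}\subset V$, and define $H_V^\Lambda$ similarly. Let $V$ be a block region. By (\ref{down}),
\begin{equation}\label{sum}
\sum_{j\ {\rm in\ the\ block}}(h_j^\Lambda+h_j'^\Lambda)\ge c_1\sum_{i\in V}\N_i^{[\Lambda]}-Cb .
\end{equation}
We put
\[
p=\log\Tr\exp\big(-(1-2\e)H_V-\e c_1\N(V)\big).
\]

\subsection{The lower bound}
\begin{lemma}\label{lower}
For $b$ large and all $m$, $\;b\log\mu\ge p-C\e b-C_\e\sqrt b$.
\end{lemma}
\begin{proof}
Denote entropy by $\cal S$. The Araki--Lieb--Thirring inequality, the Trotter--Kato formula, the Gibbs variational principle and (\ref{xh}) give
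\begin{equation}\label{gibbs}
\log\big(Z(n;0)Z'(n)\big)\ge{\cal S}(\sigma)-\sum_j\sigma(h_j+h'_j)
\end{equation}
for every state $\sigma$ of the ring in which the $\N_i$ have finite expectation.

Now let $\sigma$ be the Gibbs state on $K_V$ which belongs to $p$. Testing with $\Phi$ shows that $p\ge-Cb$. For $W\subset V$ and $s>0$ we have
\[
{\cal S}(\sigma|_W)\le s\,\sigma(\N(W))+C_s|W|.
\]
By (\ref{down}), $\N(V_0)\le C(b+H_V)$ for an interval $V_0$ which omits boundedly many sites of $V$. Use the entropy bound with a small fixed $s$ on $V_0$, and with $s=\e c_1$ on the rest. It gives $p\le-\frac14\sigma(H_V)+Cb+C_\e$. Hence $\sigma(H_V)$ and $\sigma(\N(V_0))$ are at most $Cb$ for $b$ large.

We can therefore choose an interval $W\subset V_0$, omitting $O(\sqrt b)$ sites, such that the expectation of $\N$ on its first and last two periods is $O(\sqrt b)$. By subadditivity of the entropy,
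\[
p\le{\cal S}(\sigma|_W)-\sigma(H_W)+C\e b+C_\e\sqrt b .
\]
Apply (\ref{gibbs}) to the state which is $\sigma|_W$ in every block and $\Phi$ on the other sites. By (\ref{up}), the terms not in $H_W$ contribute $O(\sqrt b)$ per block.
\end{proof}

\subsection{The upper bound}
In each period consider the gate
\[
G(\zeta)=\big((1-\zeta)x_2x_1+\zeta x_1x_2\big)x_3,
\]
with a separate variable $\zeta_l$ for the $l$-th period. Put
\[
t(\zeta)=\prod_{\rm periods}\big(G(\zeta_l)\otimes x'_2x'_1x'_3\big)\prod_{\rm periods}(x_4\otimes x'_4),\qquad f_n(\zeta)=\Tr t(\zeta)^m .
\]
If $k$ of the $\zeta_l$ are $1$ and the others are $0$, then $f_n(\zeta)=Z(n;k)Z'(n)$.

\begin{lemma}\label{diss}
There is a bounded connected neighbourhood $U$ of $[0,1]$ in $\mathbb C$ with the following property. Let $x=1-X$ and $y=1-Y$ be positive contractions, $\zeta\in U$, and $G=(1-\zeta)yx+\zeta xy$. Put ${\cal E}=\langle\xi,(X+Y)\xi\rangle$. Then
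\[
\|\xi\|^2-\|G\xi\|^2\ge{\cal E}/6,\qquad\|\xi-G\xi\|^2\le C{\cal E}.
\]
\end{lemma}
\begin{proof}
The second bound is clear. We have
\[
\|\xi\|^2-\|xy\xi\|^2\ge\|Y^{1/2}\xi\|^2+\|X^{1/2}y\xi\|^2\ge{\cal E}/3,
\]
since $\|X^{1/2}\xi\|\le\|X^{1/2}y\xi\|+\|Y\xi\|$. By symmetry and convexity the bound ${\cal E}/3$ holds for $\zeta\in[0,1]$. Changing $\zeta$ by $\tau$ adds $\tau[X,Y]$ to $G$. Both $\|[X,Y]\xi\|^2$ and $|\langle G\xi,[X,Y]\xi\rangle|$ are at most $C{\cal E}$, so small $\tau$ are allowed.
\end{proof}

\begin{lemma}\label{upper}
Given $\e$ and $b$, for all large $m$, all $n$ and all $\zeta\in U^n$,
\[
|f_n(\zeta)|\le\exp\Big(\frac nb(p+C\e b+C)\Big).
\]
\end{lemma}
\begin{proof}
Write $t(\zeta)=\prod T\prod\lambda$. Here $T$ runs over the products of the factors in a block, and $\lambda=x_j\otimes x'_j$ runs over the links. We first bound each of these by an operator on its own region.

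Fix $\Lambda$, and write $x_j=1-\tilde X_j-k_j/m$ with $k_j=(1-\e)h_j^\Lambda$. By (\ref{xh}), $\e X_j/2\le\tilde X_j\le1$ for $m$ large. Do the same for $x'_j$. In the sums below, both primed and unprimed terms of the block are included. Let $\tilde T$ be $T$ with the $k_j$ omitted. For a unit vector $\xi$ put ${\cal E}=\sum\langle\xi,\tilde X_j\xi\rangle$. Applying Lemma \ref{diss} to the factors one after another gives $\|\tilde T\xi\|^2\le1-c_b{\cal E}$ with $c_b>0$. Each factor, and its adjoint, moves $\xi$ by $O({\cal E}^{1/2})$. Expanding in $1/m$ we obtain
\[
\|T\xi\|^2\le1-c_b{\cal E}-\frac2m\sum\langle\xi,k_j\xi\rangle+C_{b,\Lambda}\Big(\frac{{\cal E}^{1/2}}m+\frac1{m^2}\Big).
\]
For $m$ large the last term is at most $c_b{\cal E}/2+1/m$. Apply (\ref{sum}) to a part $\e\sum h_j^\Lambda$ of $\sum k_j$. Apply (\ref{xh}) and (\ref{sum}), with $m$ in place of $\Lambda$, to a small multiple of $\cal E$. The result is $T^*T\le1-2R_V/m$, where
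\[
R_V=(1-2\e)H_V^\Lambda+\e c_1\sum_{i\in V}\N_i^{[\Lambda]}+\gamma_V\min(\N(V),m)-C\e b-C
\]
and $\gamma_V>0$ depends only on $\e$ and $b$. For a link, $\lambda^2\le1-(X_j+X'_j)/2$. So in the same way $\lambda^2\le1-2R_V/m$ on its region, with $R_V=\gamma_V\min(\N(V),m)-C$ and $\gamma_V$ independent of $\e$ and $b$.

Put $\hat R_V=\min(R_V,\gamma_Vm/2)$. For $m$ large, $R_V$ has finitely many eigenvalues $a$ below $\gamma_Vm/2$, and no other spectrum there. Let $z_V$ be the sum of $e^{-a}$ over them. By the min-max principle and dominated convergence, $z_V$ tends, as $m\to\infty$, to $\Tr e^{-R_V}$ with $\N(V)$ in place of $\min(\N(V),m)$. By monotone convergence we can fix $\Lambda$ so that, for all large $m$,
\[
z_V\le e^{p+C\e b+C}\ \hbox{ for blocks},\qquad z_V\le C\ \hbox{ for links}.
\]

The operators $\hat T=Te^{\hat R_V/m}$ and $\hat\lambda=e^{\hat R_V/m}\lambda$ are contractions. Consider
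\[
t_z=\prod\hat T\;\bigotimes_Ve^{-z\hat R_V}\;\prod\hat\lambda,\qquad0\le{\rm Re}\,z\le1 .
\]
Then $t_{1/m}=t(\zeta)$, and $\|t_z\|\le1$ for ${\rm Re}\,z=0$. For ${\rm Re}\,z=1$ write $e^{-z\hat R_V}=\delta_V+\eta_V$, where $\|\delta_V\|_1\le2z_V$ and $\eta_V$ is a scalar of modulus $e^{-\gamma_Vm/2}$. Expand the tensor product.

We represent each term by a network. Where $\delta_V$ occurs, we use a source and a sink for it, and keep $\hat T$ or $\hat\lambda$ as a single vertex. Where $\eta_V$ occurs, we use the tight network of $T$ or $\lambda$, whose core contains $V$, together with the vertex $e^{\hat R_V/m}$. In either case no path from an input to an output crosses the middle layer in $V$.

These tight networks have weight $e^{o(m)}$. Indeed, in Lemma \ref{gates} we only multiply boundedly many traces $\Tr e^{-\N_i/2m}$, and divide by expectations in $\Phi$ of products of gates which tend strongly to $1$. By Lemma \ref{net},
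\[
\|t_z\|_1\le\prod_V(2z_V+o(1)),\qquad{\rm Re}\,z=1 .
\]
By complex interpolation the same quantity bounds $\|t_{1/m}\|_m^m$, and hence $|f_n(\zeta)|$. Since $p\geq -Cb$, the terms $o(1)$ are absorbed for $m$ large.
\end{proof}

\subsection{Proof of Th. \ref{cont}}
Let $\delta>0$. Choose first $\e$ and then $b$ in Lemmas \ref{lower} and \ref{upper}. For all large $m$ we get $|f_n|\le(e^\delta\mu)^n$ on $U^n$.

For $s\in\mathbb C$ let $\nu(s)$ be the norm of the functional $f\mapsto f(0)+sf(1)$ on polynomials, with the supremum norm on $U$. Applying this functional in each variable of $f_n$ gives
\[
\Big|\sum_u(1+su)^nZ_u(n)Z'(n)\Big|\le(\nu(s)e^\delta\mu)^n .
\]
By Lemma \ref{transfer} the left side is a power sum of eigenvalues. Since $\chi(1/m)$ is dominant, $|1+s\chi(1/m)|\le e^\delta\nu(s)$.

So every limit point $u$ of $\chi(1/m)$ satisfies $|1+su|\le\nu(s)$ for all $s$. By the Hahn--Banach theorem, $(1,u)$ is a limit of pairs $(f(0),f(1))$ with $|f|\le1$ on $U$. Montel's theorem and the maximum principle give $u=1$.

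Thus $\chi(1/m)=e^{i\theta_m}$ with $\theta_m\to0$. For $m$ large this implies $\theta_{2m}=\theta_m/2$. For any $k$ and for $j$ large, $k\theta_{2^jkm}$ and $\theta_{2^jm}$ are small and congruent modulo $2\pi$, so they are equal. Hence $k\theta_{km}=\theta_m$, and $m\theta_m$ is the same for all large $m$. Call this value $2\pi c/24$. Then $\chi(s)=e^{2\pi ics/24}$, and $\chi(3)=\kappa^3=1$ gives $c\in8\Z$.\qed

\section{The case of invertible states}

Divide the plane into $L$ equal angular sectors $\Gamma_i$, numbered counterclockwise. Given a pure state $\psi$, stack it with a product state of qubits, so that every sector has an infinite dimensional algebra. In the GNS representation put $(\A_\psi)_i=\mathfrak A(\Gamma_i)''$. This is a ring, and stacking corresponds to the tensor product.

The following factorization is a variant of the one in \cite{NO}.

\begin{lemma}\label{factor}
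Every LGA can be written as $\alpha=\Ad u\circ\beta$, where $u$ is almost localized at $0$, $\beta$ is an LGA, and $\beta^{\pm1}(\mathfrak A(\Gamma_i))\subset\mathfrak A(\Gamma_{i-1}\cup\Gamma_i\cup\Gamma_{i+1})$.
\end{lemma}
\begin{proof}
Compress each term $h_x$ to the sector containing $x$, by slicing with a product state. The new terms generate an LGA $\beta_1$ which preserves each sector. The terms generating $\alpha\beta_1^{-1}$ decay faster than any power of the distance to the boundary rays. Repeat the step for $\alpha\beta_1^{-1}$, with the sectors rotated by $\pi/L$, to get $\beta_2$. The terms generating $\alpha\beta_1^{-1}\beta_2^{-1}$ decay away from both families of rays, so they are $O(|x|^{-\infty})$. Take $\beta=\beta_2\beta_1$.
\end{proof}

\begin{proposition}\label{lattice}
Let $\psi\otimes\psi'=\psi_0\circ\alpha$. Then $\A_\psi\otimes\A_{\psi'}$ is trivial. If the sites have bounded dimension, $\A_\psi$ is tame.
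\end{proposition}
\begin{proof}
Let $(\pi_0,\Phi)$ be the GNS representation of $\psi_0$, and let $K_i$ be its tensor factor for $\Gamma_i$. The GNS representation of $\psi\otimes\psi'$ is equivalent to $\pi_0\circ\beta$. By Lemma \ref{factor} the $K_i$ form the required factorization.

Let $n_x$ be the projection onto the orthogonal complement of the vector of $\psi_0$ at $x$. Put
\[
\N_i=\sum_{x\in\Gamma_i}(1+|x|)^3n_x .
\]
Then $\log\Tr e^{-s\N_i}=O(s^{-2/3})$.

Let $\varsigma$ be the flip of the spins of the two copies of $\psi$. The unitary $S$ implements $\beta^{\otimes2}\varsigma(\beta^{-1})^{\otimes2}$. So for $x\in\Gamma_i$ the projection $a=S(n_x\otimes1)S$ is almost localized at $x$, and is supported in $\Gamma=\Gamma_{i-2}\cup\dots\cup\Gamma_{i+2}$. The automorphism $\alpha^{\otimes2}\varsigma(\alpha^{-1})^{\otimes2}$ preserves $\psi_0\otimes\psi_0$, and $u$ is almost localized at $0$. Hence $\e_x=\|a(\Phi\otimes\Phi)\|$ is $O(|x|^{-\infty})$.

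Slice $a$ with $\psi_0\otimes\psi_0$ outside the balls about $x$ and take differences. This gives $a=\sum_la_l$, with $a_l$ supported in the part $\Gamma(x,l)$ of $\Gamma$ within distance $l$ of $x$. We have $\|a_l\|\le f(l)=O(l^{-\infty})$ and $\|a_l(\Phi\otimes\Phi)\|\le\min(2\e_x,f(l))$. For a unit vector $\xi$,
\[
\|a_l\xi\|\le\|a_l(\Phi\otimes\Phi)\|+f(l)\Big\langle\xi,\sum_{y\in\Gamma(x,l)}(n_y\otimes1+1\otimes n_y)\xi\Big\rangle^{1/2}.
\]
By the Cauchy--Schwarz inequality,
\[
a=a^*a\le O(|x|^{-\infty})+C\sum_lf(l)\sum_{y\in\Gamma(x,l)}(n_y\otimes1+1\otimes n_y).
\]
Multiply by $(1+|x|)^3\le(1+|y|)^3(1+l)^3$ and sum over $x\in\Gamma_i$. This proves (\ref{tameeq}).
\end{proof}

For invertible $\psi$, define $c(\psi)\in8\Z$ by applying Th. \ref{cont} to $\A_\psi$. By Th. \ref{chi}, $c$ is additive under stacking, and $c(\psi)=-c(\psi')$ for every inverse $\psi'$. Two states in the same phase have, after stacking with product states, a common inverse. So $c$ is a homomorphism on $\Inv$. Since $\kappa=e^{2\pi ic/24}$, statement (1) of Th. \ref{main} follows from Th. \ref{cube}.

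\section{An example}

It remains to find an invertible state with finite dimensional sites and $\omega_3\ne1$. In \S8.1 we recover, in the form we need, a state with infinite dimensional sites of the kind obtained in \cite{JST}. The shift used there is as in \cite{Ha}. In \S8.2 we truncate the sites.

\subsection{The $E_8$ ring}
The conformal net of the $E_8$ lattice is split and strongly additive, and has $\mu$-index one \cite{DX,KLM}. Its algebras for $L$ equal arcs form a ring $\A$.

Let $\B$ be the same net on an oppositely oriented circle. At one division point, remove a small arc from each circle and reconnect the four ends by two arcs running between the circles. Put the vacuum representation on each component of the new $1$-manifold. By the split and type III properties, the old and new representations of the unchanged part are unitarily equivalent. By Haag duality for one and for two intervals, the unitary maps the algebra of the removed arcs onto that of the new arcs.

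After doing this at all $L$ points we have $L$ circles. Their vacuum spaces $K_i$ show that $\A\otimes\B$ is trivial. The solitons of $\A$ are those of \cite{LX}. By \cite{Bi}, the cyclic permutation of three copies of a holomorphic net of central charge $8k$ is anomalous unless $3$ divides $k$. So $\omega_3(\A)\ne1$.

Unroll $\A\otimes\B$ to a chain on $\Z$, group a large multiple of $L$ sites into one site $K$, and put one such chain on each row of $\Z^2$. Let $\tau$ be the finite range automorphism which moves $\A$ up by one row and fixes $\B$. Let $\psi_0$ be a translation invariant pure product state, and put $\Psi=\psi_0\circ\tau$ and $\Psi'=\psi_0\circ\tau^{-1}$.

The automorphism $\tau\otimes\tau^{-1}$ consists of two layers of flips of pairs of copies of $\A$. Each flip is a circuit of depth two: apply the $w_{ij}$ on alternate intervals, and use (3) of Lemma \ref{basic} on the gaps. Hence there is a smooth path $\gamma_s$ of translation invariant finite depth circuits from the identity to $\tau\otimes\tau^{-1}$. In particular $\A_\Psi$ is invertible.

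\begin{lemma}\label{edge}
$\omega_3(\A_\Psi)=\omega_3(\A)$.
\end{lemma}
\begin{proof}
The state $\Psi$ pairs $\A$ in row $y$ with $\B$ in row $y+1$. So $\Psi^{\otimes3}$ is invariant under the automorphism $\theta$ which cyclically permutes the three copies of the rows $y\ge1$ and the three copies of $\A$ in row $0$.

Let $\Gamma$ be the union of $30$ sectors around the positive horizontal axis. Define an automorphism $\rho$ of $\mathfrak A(\Gamma)^{\otimes3}$ as $\theta$ off row $0$, and as a soliton of $\A^{\otimes3}$, placed well inside $\Gamma$, on row $0$. It is locally normal and agrees with $\theta$ on all but finitely many sites. Hence it extends to the weak closure. The extension is a soliton of $\A_\Psi^{\otimes3}$. Its cube is implemented by the same unitary $v$ as the cube of the soliton on row $0$, so the two obstructions agree.
\end{proof}

\subsection{Finite dimensional sites}
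We use the following case of Th. 2 of \cite{Ya}, which allows infinite dimensional sites. Let $\sum_xk_x$ be a translation invariant Hamiltonian with bounded terms of a given finite range. Let $Q_x$ be the projection onto the complement of the vector of $\psi_0$ on the support of $k_x$. Given $0<a\le b$, there is $\e>0$ such that, if $k_x$ is within $\e$ in norm of an operator between $aQ_x$ and $bQ_x$, then on large tori there is a unique ground state, with a uniform gap and a thermodynamic limit. Along a smooth path of such Hamiltonians the limit states are related by an LGA \cite{BMNS,NSY}.

Let $P$ be a finite rank projection on $K$ which fixes the vector of $\psi_0$. For a projection $h$ supported on a finite set $X$, put
\[
h^P=P_XhP_X+(1-P_X),\qquad P_X=\bigotimes_{x\in X}P .
\]
Then $h\le2h^P$, and $h^P$ commutes with $P$ at every site.

Apply this in the doubled system to the projections $h=\gamma_s^{-1}(n_x)$, where $x$ runs over the sites of both copies and $X\ni x$ is independent of $s$. Let $H_s$ be the sum of the $h^P$. The terms $k_x=\gamma_s(h^P)$ satisfy $n_x/2\le k_x\le1$. Moreover $\|k_x-Q_xk_xQ_x\|\to0$ as $P\to1$, uniformly in $s$. Combine the terms of the two copies at each lattice point, and replace the summands $n_x/2$ by their average over the support. This does not change the Hamiltonian, and it gives a lower bound $aQ_x$ with $a$ independent of $P$. So for $P$ large the quoted theorem applies to $\gamma_s(H_s)$ for all $s$.

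In the unique ground state of $H_s$, each $P$ has the value $0$ or $1$, the same at all sites of one copy. The value $0$ would cost energy at least $1$ per site, which is more than the energy of $\psi_0\circ\gamma_s$. Hence we may restrict $H_s$ to the finite dimensional sites $PK$. At $s=0$ its ground state is a product state. At $s=1$ the restricted Hamiltonian does not couple the two copies, so its ground state has the form $\psi_1\otimes\psi_1'$. Thus $\psi_1$ is an invertible state with finite dimensional sites.

The same argument applies, on one copy, to the terms $(1-s)h+sh^P$ with $h=\tau^{-1}(n_x)$. It shows that $\psi_1$, regarded as a state on the sites $K\cong PK\otimes K$, differs from $\Psi$ by an LGA. So $\Psi'$ is an inverse both of $\Psi$ and of $\psi_1$ stacked with a product state. By Prop. \ref{lattice} and Th. \ref{chi}, the rings $\A_{\psi_1}$ and $\A_\Psi$ have the same $\kappa$. By Th. \ref{cube} and Lemma \ref{edge},
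\[
e^{2\pi ic(\psi_1)/24}=\omega_3(\A)\ne1 .
\]
The image of $c$ is therefore infinite cyclic, and $c$ splits over it. This completes the proof of Th. \ref{main}.

\medskip
We have shown that $c(\psi_1)\equiv\pm8$ modulo $24$, and we conjecture that $c(\psi_1)=\pm8$. The reason is heuristic. For a conformal net, $Z_m(k)$ should be the partition function of a long torus whose short circle is twisted by the fraction $k/m$ of a turn. The vacuum then dominates, with the phase $e^{\pm2\pi ick/24m}$, where $c$ is the Virasoro central charge.

\end{document}
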